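\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\def\qed{\hfill ~\vrule height6pt width6pt depth0pt\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\huaF}{\mathcal F}
\newcommand{\huaA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Left-symmetric algebroids and affine structures on closed hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\footnotetext{{\it Keywords}: left-symmetric algebroid, affine manifold, hyperbolic 3-manifold, simplicial volume, taut foliation}
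\footnotetext{{\it MSC}: 53C05, 57M50, 57K32, 57R30, 17D25}

\begin{abstract}
In this paper, we construct a closed hyperbolic 3-manifold with a flat torsion-free connection. Equivalently, its tangent Lie algebroid comes from a left-symmetric algebroid. This disproves the conjecture that closed hyperbolic 3-manifolds have no affine structures. It also disproves the conjecture of Bucher, Connell and Lafont that closed affine manifolds have zero simplicial volume. As a consequence, every closed oriented 3-manifold is dominated by a closed affine 3-manifold.
\end{abstract}

\section{Introduction}

A basic problem about left-symmetric algebras is to decide which Lie algebras occur as their commutator algebras. Geometrically, one asks which Lie groups have a left-invariant affine structure. Semisimple Lie algebras never occur \cite{Helmstetter}. Milnor raised the question for solvable ones \cite{Milnor}, and Benoist showed that even a nilpotent Lie algebra may fail to occur \cite{Benoist95}.

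The same problem can be posed for left-symmetric algebroids \cite{LSBC}. Liu, Sheng and Bai developed their bialgebroid theory in \cite{LSB}, where the geometric examples start from a left-symmetric structure on a tangent bundle $TM$. Such a structure is an affine structure on $M$, and it is not known which closed manifolds have one. A closed surface has one only if its Euler characteristic is zero \cite{Benzecri}. In dimension three, the complete structures were classified by Fried and Goldman \cite{FG}, and the radiant ones by Barbot and Choi \cite{Barbot,Choi01}. See \cite{CDM} for obstructions on Seifert manifolds, and \cite{Goldman,ST} for examples and a survey.

By analogy with semisimple Lie algebras and with surfaces, negative curvature has been expected to exclude affine structures. There are two precise conjectures.
\begin{itemize}
\item[(A)] A closed hyperbolic 3-manifold has no affine structure.
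\item[(B)] A closed affine manifold has zero simplicial volume.
\end{itemize}
Conjecture (A) is recorded as well known in the introduction of \cite{Choi14}, together with a result of Fried confirming it for hyperbolic surgeries on the figure-eight knot. Conjecture (B) is due to Bucher, Connell and Lafont \cite{BCL}. They proved it for aspherical manifolds whose holonomy is injective and contains a nontrivial translation.

Our aim is to show that both conjectures are false. We prove that {\em there is a closed orientable hyperbolic 3-manifold with an affine structure} (Theorem \ref{thm:main}). Its transition maps have the form
$$(x,y,z)\longmapsto(a_1x+b_1,\ a_2y+b_2,\ a_3z+b_3).$$
The construction is summarized in the following diagram:
$$
\T\setminus L\ \xrightarrow{\ \mbox{\footnotesize deform and compactify}\ }\ W\ \xrightarrow{\ \mbox{\footnotesize glue copies}\ }\ N\ \xrightarrow{\ \mbox{\footnotesize surgery}\ }\ M.
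$$
Here $\T$ is a flat 3-torus and $L$ is a link of six closed geodesics. After a small deformation of the holonomy, each end of $\T\setminus L$ can be closed off by a totally geodesic torus. Copies of the resulting manifold $W$ glue to a closed affine manifold $N$, which contains incompressible tori. The gluing maps have free parameters. We use them to produce three graphs in $N$, each made of two closed geodesics and an arc, which together cross all these tori. Finally we replace a neighborhood of each graph by an explicit affine manifold with incompressible boundary of genus two. No incompressible torus is left, and $M$ is hyperbolic by Thurston's theorem.

Several ideas come from earlier work. Affine manifolds with diagonal holonomy were assembled from pieces along coordinate hyperplanes by Smillie and by Benoist, see \cite{Benoist00}. Ballas, Danciger and Lee deformed cusps into totally geodesic tori and then doubled, in convex projective geometry \cite{BDL}. We pass from a deformed holonomy to a deformed structure by the Ehresmann--Thurston argument \cite{Goldman}. The piece inserted in the last step is modelled on Hirsch's foliation \cite{Hirsch}. See also \cite{Inaba} for transversely affine foliations with exceptional minimal sets.

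Section 2 fixes the terminology and states the results that we quote. Section 3 describes the two local operations, compactification and surgery. In Section 4, we construct $W$. In Section 5, we construct $N$ and $M$, prove that $M$ is hyperbolic, and give applications.

All products, quotients, powers and inequalities of vectors in $\R^2$ are taken coordinatewise. We write $\one=(1,1)$ and $[u,u']=\{w\in\R^2\mid u\le w\le u'\}$.

\section{Preliminaries}

This section collects what we need about affine structures and 3-manifolds.

\subsection*{Left-symmetric algebroids and affine manifolds}

A {\bf left-symmetric algebroid} is a vector bundle $A\to M$ with a bundle map $a:A\to TM$ and a bilinear product on $\Gamma(A)$ such that $u\cdot(v\cdot w)-(u\cdot v)\cdot w$ is symmetric in $u,v$, and
$$(fu)\cdot v=f(u\cdot v),\qquad u\cdot(fv)=f(u\cdot v)+a(u)(f)v,\qquad f\in C^\infty(M).$$
For $A=TM$ and $a=\id$, these products are exactly the flat torsion-free connections $u\cdot v=\nabla_uv$. As in \cite{LSB}, the algebroid is then denoted by $T_\nabla M$. Such a connection is the same as an {\bf affine structure}, that is, a maximal atlas with locally affine transition maps. It is determined by a developing map from the universal cover to $\R^n$, which is a local diffeomorphism equivariant under the holonomy representation.

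\subsection*{Diagonal affine structures}

An affine map is {\bf diagonal} if it has the form $(x_i)\mapsto(a_ix_i+b_i)$. The $a_i$ are its {\bf multipliers}, and the map is {\bf positive} if all $a_i>0$. A positive diagonal map $g$ has real powers $g^t$.

A {\bf diagonal affine manifold} is a 3-manifold with an atlas whose transition maps are locally diagonal. It has three line fields parallel to the coordinate axes. It also has three foliations $\huaF_x,\huaF_y,\huaF_z$ by the level surfaces of the coordinates.

When one of the three directions has been chosen, we write the coordinates as $(w,z)\in\R^2\times\R$, with $z$ along that direction. We call $w$ {\bf transverse} and $z$ {\bf longitudinal}.

\begin{defi}
A positive diagonal map is a {\bf saddle} if, for this map or its inverse, both transverse multipliers are less than $1$ and the longitudinal multiplier is greater than $1$. A {\bf saddle geodesic} is a closed leaf of the longitudinal line field whose holonomy is a saddle.
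\end{defi}

\subsection*{Three-manifolds}

We use the standard theory of incompressible surfaces \cite{Jaco}. A properly embedded annulus is {\bf essential} if it is incompressible and not boundary-parallel.

\begin{thm}{\rm\cite{Thurston}}\label{thm:Thurston}
Let $M$ be a closed orientable irreducible 3-manifold which contains a two-sided incompressible surface of positive genus. If $M$ is not Seifert fibered and contains no incompressible torus, then $M$ is hyperbolic.
\end{thm}

A foliation by surfaces is {\bf taut} if every leaf meets a closed transversal. A foliation of a closed manifold without compact leaves is taut. The next result goes back to Roussarie and Thurston.

\begin{thm}{\rm\cite{Gabai,Roussarie}}\label{thm:RT}
Let a closed orientable 3-manifold have a smooth co-oriented taut foliation. Then every incompressible torus is homotopic to an immersion which either maps into a leaf, or is transverse to the foliation except at isolated saddle tangencies.
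\end{thm}

\begin{thm}{\rm\cite{Hui}}\label{thm:Hui}
Let $L$ be a finite disjoint union of closed geodesics in a flat 3-torus. Suppose that three components have linearly independent directions, and that no component can be carried to another by a straight-line path of translations while avoiding the remaining ones. Then the complement of $L$ is hyperbolic.
\end{thm}

\section{Saddle ends and affine surgery}

In this section, we describe two operations on diagonal affine manifolds. The first one closes an end by a torus. The second one replaces a handlebody of genus two by a manifold with incompressible boundary.

Fix $w^0\in\R^2$, real numbers $p_1,p_2,q_1,q_2,d,b,k$, and a nonconstant solution $\psi$ of $\psi'=b+k\psi$. For $r>0$ and $\theta,t\in\R$, put
\begin{equation}\label{eq:model}
\Phi(r,\theta,t)=\big(w^0_1+e^{p_1\theta+q_1t}r\cos\theta,\ \ w^0_2+e^{p_2\theta+q_2t}r\sin\theta,\ \ \psi(t+d\theta)\big).
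\end{equation}
Let $\Z^2$ act by $m:\theta\mapsto\theta+2\pi$ and $l:t\mapsto t+4$. Then $\Phi$ intertwines $m$ and $l$ with two commuting positive diagonal maps. Put $\bar p_i=p_i-dq_i$.

\begin{lem}\label{lem:end}
Suppose that $kq_1<0$, $kq_2<0$ and $|\bar p_1-\bar p_2|<2$. Let $\Omega$ be the universal cover of $\R^2\setminus\{w^0\}$, and let $J=\psi(\R)$, an open half-line with endpoint $z^0=-b/k$. Then $\Phi$ lifts to a diffeomorphism onto $\Omega\times J$. The quotient $(\Omega\times\bar J)/\Z^2$ is a diagonal affine manifold whose boundary is a torus. The function $r$, extended by zero on the boundary, is continuous and proper on this quotient.
\end{lem}
\pf Use $\zeta=t+d\theta$ in place of $t$. For fixed $\zeta$, the Jacobian of the first two components of $\Phi$ is a positive multiple of $1+(\bar p_2-\bar p_1)\sin\theta\cos\theta$, so it is positive. These components send rays to rays and preserve each quadrant. This gives the first assertion.

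The flow $w-w^0\mapsto(e^{q_1t},e^{q_2t})(w-w^0)$ acts freely and properly on $\Omega$, with orbit space $\R$, since $q_1q_2>0$. The element $l$ is its time $4$ map. The element $m$ commutes with the flow and moves every orbit forward by four quadrants. Thus $\Z^2$ acts freely, properly and cocompactly on $\Omega$, which gives the second assertion.

Over a compact subset of $\Omega$ the angle $\theta$ is bounded, and
$$r^2=\sum_{i=1}^2e^{-2\bar p_i\theta-2q_i\zeta}(w_i-w_i^0)^2.$$
As $z\to z^0$ we have $k\zeta\to-\infty$, so $r\to0$ uniformly. At the other end of $J$, $r\to\infty$ uniformly.\qed

An end which is isomorphic to $\{0<r<\delta\}/\Z^2$ will be called a {\bf saddle end}, with {\bf apex} $(w^0,z^0)$. By Lemma \ref{lem:end}, it is compactified by a torus which develops into the plane $z=z^0$.

Let $h$ be a positive diagonal map fixing the apex. It has a lift to $\Omega\times\R$ which preserves every quadrant and commutes with $\Z^2$. The reflection $R$ in the plane $z=z^0$ also commutes with $\Z^2$. Therefore two copies of a compactified saddle end can be glued along their tori, with $Rh$ as the change of coordinates. We call $h$ the {\bf twist} of this gluing.

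A saddle geodesic $c$ with holonomy $s$ has a neighborhood isomorphic to a neighborhood of the core of $(\R^2\times J)/\langle s\rangle$, where $J$ is a half-line bounded by the fixed level of $s$. Removing $c$ thus creates a saddle end with $p_1=p_2=d=0$. To {\bf blow up} $c$ means to remove it and add the torus of Lemma \ref{lem:end}. Topologically, this removes an open tubular neighborhood of $c$.

\medskip
Next we define the piece used in the surgery. Fix $v>0$ in $\R^2$, $\Lambda\in(0,\frac13)^2$ and $\nu\in(0,\frac12)$. Put
$$a=\frac{\Lambda v}{2\cdot\one-\Lambda},\qquad D=[-2a,2a],\qquad f_0(w)=a+\Lambda(w-a),\qquad f_1(w)=-a+\Lambda(w+a).$$
The rectangles $f_0D$ and $f_1D$ lie in $\Int D$, and their projections to each axis are disjoint. So $P=D\setminus\Int(f_0D\cup f_1D)$ is a pair of pants. Define
$$F_0(w,z)=\Big(f_0(w),\frac z\nu\Big),\qquad F_1(w,z)=\Big(f_1(w),1-\frac{1-z}\nu\Big).$$
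Let $X$ be the quotient of $P\times[0,1]$ by the identifications
\begin{equation}\label{eq:X}
\begin{aligned}
F_0&:\partial D\times[0,\nu]\longrightarrow\partial(f_0D)\times[0,1],\\
F_1&:\partial D\times[1-\nu,1]\longrightarrow\partial(f_1D)\times[0,1].
\end{aligned}
\end{equation}
It is a compact orientable diagonal affine manifold with piecewise planar boundary. Its boundary has genus two and consists of three parts:
\begin{itemize}
\item the bottom face, which is the torus $(\R^2\setminus\{a\})/\langle f_0\rangle$ with the disc $\Int f_1D$ removed;
\item the top face, which is the torus $(\R^2\setminus\{-a\})/\langle f_1\rangle$ with the disc $\Int f_0D$ removed;
\item the annulus $\partial D\times[\nu,1-\nu]$.
\end{itemize}
Put $s=F_0^{-1}F_1F_0$ and $s'=F_1^{-1}F_0F_1$. These are the saddles with multipliers $(\Lambda,\nu^{-1})$ and with fixed points $(-v,\nu)$ and $(v,1-\nu)$ respectively.

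\begin{defi}
Let $c,c'$ be distinct saddle geodesics of the same direction in a diagonal affine manifold $N$, and let $Y$ be obtained by blowing them up. A {\bf bridge} consists of $c$, $c'$ and a diagonal affine immersion $j:D\times[\nu,1-\nu]\to Y$, for some $v,\Lambda,\nu$ as above, with the following property. Near its bottom and top faces, $j$ is the natural map to
$$\big((\R^2\setminus\{-v\})\times[\nu,\infty)\big)/\langle s\rangle\quad\mbox{and}\quad\big((\R^2\setminus\{v\})\times(-\infty,1-\nu]\big)/\langle s'\rangle,$$
and these are the models of $Y$ near the tori of $c$ and $c'$ respectively.
\end{defi}

The map $j$ is injective on its bottom face, because $f_0D$ lies in the interior of a fundamental domain of $f_1$. Each segment $j(\{w\}\times[\nu,1-\nu])$ is a whole leaf of the longitudinal line field of $Y$. Hence $j$ is an embedding. Put
$$Z=Y\setminus j(\Int D\times[\nu,1-\nu]).$$
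Topologically, $Z$ is the exterior in $N$ of a trivalent graph formed by $c$, $c'$ and an arc. We call it the {\bf graph of the bridge}. Several bridges are {\bf disjoint} if the compact subsets $c\cup c'\cup j(D\times(\nu,1-\nu))$ of $N$ are disjoint.

\begin{pro}\label{pro:surgery}
Let $N$ be a closed diagonal affine manifold with a bridge. Then $Z$ and $X$ glue to a closed diagonal affine manifold. The curves
\begin{equation}\label{eq:curves}
\partial D\times\{1\},\qquad\partial D\times\{\tfrac12\},\qquad\partial D\times\{0\}
\end{equation}
of $\partial X$ are identified with meridians of the three edges of the graph. The same holds for several disjoint bridges, with one piece $X$ for each.
\end{pro}
\pf The map $F_0^{-1}$ conjugates $F_1$ to $s$. It takes the top face of $X$ onto the torus of $c$ with $\Int D$ removed. In these coordinates $X$ lies below the plane $z=\nu$ and $Z$ lies above it, so the charts fit together. In the same way, $F_1^{-1}$ attaches the bottom face to the torus of $c'$. The annulus is attached by $j$. There $X$ lies on the side $w\in D$ and $Z$ lies on the other side.

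It remains to check the two circles where these parts meet. Near $\partial D\times\{\nu\}$ there are three pieces:
\begin{itemize}
\item $P\times[0,1]$ fills the region $w\in D$;
\item $F_0^{-1}(P\times[0,1])$ fills the region $w\notin\Int D$, $z\le\nu$;
\item $Z$ fills the region $w\notin\Int D$, $z\ge\nu$.
\end{itemize}
Together they form a neighborhood of this circle in $\R^3$. The other circle is symmetric.

The first and last curves in \eqref{eq:curves} go once around the axes of $s$ and $s'$, and the middle one goes around the image of $j$. So they are meridians.\qed

We need two properties of $X$. The first one is a standard fact about books of $I$-bundles, and we include a proof.

\begin{lem}\label{lem:X}
The manifold $X$ is irreducible, has incompressible boundary, and contains no incompressible torus. Every boundary curve of an essential annulus in $X$ is isotopic in $\partial X$ to one of the curves \eqref{eq:curves}.
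\end{lem}
\pf A regular neighborhood $V$ of $\partial D\times[0,1]$ in $X$ is a solid torus. The closure of its complement is a copy of $P\times I$, attached along the union $\huaA=\partial P\times I$ of three parallel longitudinal annuli of $\partial V$. These annuli are incompressible on both sides, so $X$ is irreducible.

Let $F$ be an incompressible torus, a compressing disc for $\partial X$, or an essential annulus. Make $F\cap\huaA$ minimal, among all compressing discs in the second case, and by isotopy in the other cases. The usual innermost circle and outermost arc arguments leave only core circles and spanning arcs of $\huaA$. For annuli this uses the incompressibility of $\partial X$, which is established first.

Distinct boundary curves of $P$ are not freely homotopic, even up to orientation. So an incompressible annulus in $P\times I$ with boundary in $\huaA$ is parallel into $\huaA$. A torus $F$ is therefore disjoint from $\huaA$. This is impossible, since $V$ and $P\times I$ have free fundamental groups.

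No closed curve in $\partial V$ or in $\partial(P\times I)$ meets $\huaA$ in exactly one spanning arc. Hence no arc of $F\cap\huaA$ cuts a disc from $F$. A compressing disc is then disjoint from $\huaA$. This is impossible, since the components of $\partial X\setminus\huaA$ are incompressible in their pieces.

If an annulus $F$ meets $\huaA$ in arcs, these cut it into rectangles, some of which lie in $V$. The boundary of such a rectangle crosses $\huaA$ twice. As there are three annuli, it crosses the same one in opposite directions. So the rectangle is parallel into $\partial V$, and an outermost one can be pushed across $\huaA$. This contradicts minimality. Thus $\partial F$ lies in $\partial X\setminus\huaA$, which consists of two pairs of pants and three annuli with cores \eqref{eq:curves}. Every essential simple closed curve there is isotopic to one of these cores.\qed

\begin{lem}\label{lem:leafX}
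In a manifold obtained by Proposition \ref{pro:surgery}, no compact leaf of any of the three foliations meets $X$.
\end{lem}
\pf Use the coordinates $(w,z)$ of $X$. A compact leaf of the foliation $z=\mathrm{const}$ contains $P\times\{z\}$ for only finitely many $z$. By \eqref{eq:X}, this finite set is preserved by $z\mapsto\nu z$ and by $z\mapsto1-\nu(1-z)$. These contractions have different fixed points, so the set is empty.

Now let a leaf of the foliation $w_i=\mathrm{const}$ contain a point $(w,z)$ of $X$. Then it contains $(w,0)$ and $(w,1)$. By the symmetry between the two faces, we may assume that $w_i\ne a_i$. The bottom face is covered by
$$\R^2\setminus\Big(\{a\}\cup\bigcup_{n\in\Z}\Int f_0^nf_1D\Big).$$
The rectangles $f_0^nf_1D$ have disjoint projections to each axis. So the line through $w$ with constant $i$-th coordinate meets at most one of them, and the leaf contains the image of a half-line starting at $w$. Applying $f_0^n$ to distant parts of this half-line, we find plaques of the leaf at all the levels $a_i+\Lambda_i^n(w_i-a_i)$, $n\gg0$, along one compact transversal. Hence the leaf is not compact.\qed

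\section{An affine structure on a link exterior}

In this section, we construct a compact manifold $W$ with six compactified saddle ends. Then we find affine boxes which join its boundary tori in pairs.

Let $\T=\R^3/4\Z^3$. Let $L\subset\T$ be the union of the six disjoint circles
$$(y,z)\in\{(0,1),(2,3)\},\qquad(z,x)\in\{(0,1),(2,3)\},\qquad(x,y)\in\{(0,1),(2,3)\}.$$
We call them the $x$-lines, the $y$-lines and the $z$-lines. In each pair, the one given by $(0,1)$ is the first. Put $W^\circ=\T\setminus L$.

A path of translations from one $z$-line to the other passes through an odd value of $x$, where it meets a $y$-line. By cyclic symmetry and Theorem \ref{thm:Hui}, $W^\circ$ has a complete hyperbolic metric. Its six ends are cusps.

The maps
$$(x+2,-y,2-z),\qquad(2-x,y+2,-z),\qquad(-x,2-y,z+2)$$
and the identity form a group $G\cong(\Z/2)^2$. It acts freely on $\T$ and preserves $L$ and the orientation. The first map is a screw motion along each $x$-line. It exchanges the two $y$-lines, and also the two $z$-lines, reversing their directions. The other maps behave cyclically.

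Put $\Gamma=\pi_1(W^\circ/G)$. The flat structure gives a developing map $\Phi_0$ and a diagonal holonomy representation $\rho_0$ of $\Gamma$. Its multipliers are the three nontrivial characters $e_x,e_y,e_z$ of $G$. Let $m_x$ be the right-handed meridian of the first $x$-line, and let $l_x$ be a nearby parallel circle, directed by increasing $x$. Define $m_y,l_y,m_z,l_z$ in the same way.

\begin{lem}\label{lem:homology}
We have $\dim H^1(\Gamma;\R_{e_x})=1$. A homomorphism $\alpha:\Gamma\to\R$ may take arbitrary values on $l_x,l_y,l_z$, and it satisfies
\begin{equation}\label{eq:linking}
\alpha(m_x)=\alpha(l_y)+\alpha(l_z)-\alpha(l_x).
\end{equation}
The same holds after a cyclic permutation of $x,y,z$.
\end{lem}
\pf Consider the exact sequence of real $G$-modules
$$H_2(\T)\longrightarrow H_2(\T,W^\circ)\longrightarrow H_1(W^\circ)\longrightarrow H_1(\T)\longrightarrow0.$$
The second term is spanned by the six meridian discs and is isomorphic to $1^{\oplus3}\oplus e_x\oplus e_y\oplus e_z$. Both $H_2(\T)$ and $H_1(\T)$ are isomorphic to $e_x\oplus e_y\oplus e_z$, and the first map is injective. Hence
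$$H_1(W^\circ)\cong1^{\oplus3}\oplus e_x\oplus e_y\oplus e_z.$$
This gives the dimension. It also shows that $\alpha(m_x),\alpha(m_y),\alpha(m_z)$ are arbitrary. On the meridian and the parallel circle of a second line, $\alpha$ takes the negatives of its values for the first line.

Translate $l_z$ from near $(x,y)=(0,1)$ to near $(2,3)$. It crosses the first $y$-line at $x=1$ and the second $x$-line at $y=2$. By Stokes' formula in the $(z,x)$-plane and in the $(y,z)$-plane, these crossings change the value of $\alpha$ by $-\alpha(m_y)$ and $-\alpha(m_x)$. The final value is $-\alpha(l_z)$. Thus
$$2\alpha(l_z)=\alpha(m_x)+\alpha(m_y).$$
This relation and its cyclic permutations give the remaining assertions.\qed

\begin{pro}\label{pro:holonomy}
There is a smooth path $\rho_\varepsilon$ of diagonal representations of $\Gamma$, starting at $\rho_0$, such that for small $\varepsilon>0$ the holonomy of a parallel circle of each line of $L$ is a saddle in the direction of that line.
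\end{pro}
\pf We deform each coordinate separately, beginning with $x$. The manifold $W^\circ/G$ is aspherical. It is homotopy equivalent to a complex with one vertex, $n$ edges and $n-1$ faces. Let $\alpha\in\mathrm{Hom}(\Gamma,\R)$, and let $\beta\in\R^n$ be a function on the generators. The maps
$$x\longmapsto e_x(\gamma)e^{\alpha(\gamma)}x+\beta(\gamma)$$
define a representation if and only if $\Psi(\alpha,\beta):=d_\alpha\beta\in\R^{n-1}$ vanishes. Here $d_\alpha$ is the cellular coboundary twisted by $e_xe^\alpha$. Let $(0,\beta_0)$ correspond to $\rho_0$.

The cokernel of $\partial_\beta\Psi$ at this point is $H^2(\Gamma;\R_{e_x})$. It has dimension one, since $H^0=0$, $\dim H^1=1$ and the Euler characteristic is zero. The third cohomology relative to the boundary is $H_0(\Gamma;\R_{e_x})=0$, by duality. So the restriction of $H^2$ to the torus around the $x$-line is surjective. As $e_x$ is trivial on this torus, the restriction is an isomorphism onto $\R$.

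The class of $\partial_\alpha\Psi(\dot\alpha)$ in the cokernel is $\pm\dot\alpha\cup\beta_0$. Since $\beta_0(m_x)=0$ and $\beta_0(l_x)=4$, its restriction to the torus is a nonzero multiple of $\dot\alpha(m_x)$. Thus $\Psi$ is a submersion at $(0,\beta_0)$. Moreover, every $\dot\alpha$ with $\dot\alpha(m_x)=0$ is the first component of the velocity of a path in $\Psi^{-1}(0)$.

The same argument applies to $y$ and $z$. By \eqref{eq:linking}, the following velocities are allowed:
$$
\begin{array}{c|rrr}
&l_x&l_y&l_z\\\hline
\dot\alpha^x&-1&1&-2\\
\dot\alpha^y&1&-1&-2\\
\dot\alpha^z&1&1&2
\end{array}
$$
Indeed, in each row the diagonal entry is the sum of the other two. In each column the diagonal entry has the sign opposite to that of the other two. So the three first lines have saddle holonomy for small $\varepsilon>0$. The multipliers for a second line are the inverses of those for the first.\qed

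\begin{pro}\label{pro:W}
For small $\varepsilon>0$, $W^\circ$ has a diagonal affine structure with positive holonomy $\rho_\varepsilon$ and with six saddle ends. Thus it is the interior of a compact diagonal affine manifold $W$ bounded by six tori. The Euclidean circles in $W^\circ$ parallel to the $z$-axis are transverse to $\huaF_z$.
\end{pro}
\pf Near a line of $L$, take cylindrical coordinates $(r,\theta,t)$, where $t$ is the coordinate along the line. Let $m,l$ be the corresponding deck transformations. The screw motion along the line lifts to an element of $\Gamma$ which commutes with $m$ and $l$. Its transverse multipliers under $\rho_\varepsilon$ are close to $-1$. So it has a unique transverse fixed point $w^0$, which converges to the position of the line as $\varepsilon\to0$. The point $w^0$ is also fixed by the transverse parts of $\rho_\varepsilon(m)$ and $\rho_\varepsilon(l)$. Write their multipliers as $e^{2\pi p_i}$ and $e^{4q_i}$.

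The longitudinal part of $\rho_\varepsilon(l)$ is close to the translation by $4$. It is the time $4$ map of an equation $\psi'=b+k\psi$. The longitudinal part of $\rho_\varepsilon(m)$ commutes with it, so it is the time $2\pi d$ map for some $d$. As $\varepsilon\to0$, we have $b\to1$ and $p_i,q_i,k,d\to0$. Take $\psi(0)=0$. Then \eqref{eq:model} is $\rho_\varepsilon$-equivariant and converges smoothly to $\Phi_0$ on compact sets. By Proposition \ref{pro:holonomy}, it satisfies the assumptions of Lemma \ref{lem:end}. We extend it equivariantly to all lifts of the end.

Choose a smooth function $\chi$ on the universal cover whose translates under $\pi_1(W^\circ)$ form a locally finite partition of unity. The map
$$p\longmapsto\sum_{\gamma\in\pi_1(W^\circ)}\chi(\gamma^{-1}p)\,\rho_\varepsilon(\gamma)\Phi_0(\gamma^{-1}p)$$
is also equivariant and converges to $\Phi_0$. Fix a small $\delta>0$. Using a cutoff function of $r$, interpolate between this map on $r\ge2\delta$ and the maps \eqref{eq:model} on $r\le\delta$. The result $\Phi_\varepsilon$ is equivariant. On the compact part it is $C^1$-close to $\Phi_0$, and hence it is a local diffeomorphism everywhere.

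The last assertion says that the third component of $\Phi_\varepsilon$ has positive derivative in the Euclidean $z$-direction. This is clear on the compact part and near the $z$-lines. Near another line, at height $z_0$, that component is a constant plus $e^{p\theta+qt}(z-z_0)$. Since $|(z-z_0)\partial_z\theta|\le1$ and $p$ is small, its derivative is positive.\qed

\begin{pro}\label{pro:box}
Fix one of the three directions, and put $U=(-\frac12,\frac12)^2$. For small $\varepsilon>0$, the two boundary tori of this direction can be named $\partial_-W$ and $\partial_+W$ so that there are a diagonal affine immersion $B=U\times[z_-,z_+]\to W$ and saddles $\gamma_\pm$ with the following properties.
\begin{itemize}
\item[\rm(i)] Near $U\times\{z_\pm\}$, the immersion is the natural map into one quadrant of the model of $\partial_\pm W$. The map $\gamma_\pm$ is the holonomy of the element $l^{-1}$ of this model, which preserves the quadrant.
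\item[\rm(ii)] The multipliers of $\gamma_-$ are $(\lambda,\mu^{-1})$ and those of $\gamma_+$ are $(\lambda^{-1},\mu)$, where $\lambda>\one$ and $\mu>1$.
\item[\rm(iii)] As $\varepsilon\to0$, the transverse parts of both $\gamma_-$ and $\gamma_+$ converge to the translation by $\one$.
\end{itemize}
\end{pro}
\pf We treat the $z$-direction. The other directions reduce to the same argument by a cyclic permutation and the translation by $(2,2,2)$, which exchanges the first and second lines.

Choose a lift of the point $o=(1,2,\frac32)$ to the universal cover. Lift the prisms
$$(0,1)\times(1,2)\times\R\quad\mbox{and}\quad(1,2)\times(2,3)\times\R$$
so that both have this point in their closure. Let $l,l'$ be the deck transformations which move them up by $4$, and let $g,g'$ be their holonomies. By the table above, $g$ has multipliers $(\lambda^{-1},\mu)$ and $g'$ has multipliers $(\lambda,\mu^{-1})$, with $\lambda>\one$ and $\mu>1$. Let $(x_-,y_-,z_-)$ and $(x_+,y_+,z_+)$ be their fixed points. As $\varepsilon\to0$, we have $(x_-,y_-)\to(0,1)$, $(x_+,y_+)\to(2,3)$ and $z_\pm\to\pm\infty$.

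Straight below $o$ lies the $y$-line at height $0$, and straight above $o$ lies the $x$-line at height $3$. Their lifts are adjacent to both prisms. Let $\xi$ be the $x$-coordinate of the axis $w=w^0$ in the model of the former. Let $\eta$ be the $y$-coordinate of the axis of the latter. Then $\xi\to1$ and $\eta\to2$. We let $g,g'$ act on single coordinates, and put
$$Q=(x_-,\xi)\times(y_-,g^{-1}\eta),\qquad Q'=(g'\xi,x_+)\times(\eta,y_+).$$

We claim that $\Phi_\varepsilon$ has an inverse branch $\iota$ on $Q\times(-3,2)$. This box tends to $(0,1)\times(1,2)\times(-3,2)$, whose closure meets just three lines. They are the first $z$-line, the $y$-line at height $0$, and the $x$-line at height $-1$. The axis of the last one has $y$-coordinate $g^{-1}\eta$. So $Q\times(-3,2)$ lies in the appropriate quadrant of the first axis, and in the appropriate half-space bounded by a coordinate plane through each of the other two axes. On these quadrants and half-spaces, \eqref{eq:model} has an inverse on any given bounded set once $\varepsilon$ is small. This inverse converges uniformly to the one for $\varepsilon=0$, and it defines $\iota$ near the three lines. Away from them, $C^1$-closeness gives a unique inverse branch close to that of $\Phi_0$. By uniqueness these branches agree on their overlaps, which proves the claim.

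We have $gQ\subset Q$. On the connected set $Q\times(-3,g^{-1}(2))$, both $\iota$ and $l^{-1}\iota g$ are inverse branches of $\Phi_\varepsilon$. They agree away from the lines, so they are equal. Hence the maps $l^{-n}\iota g^n$, $n\geq0$, extend $\iota$ to $Q\times(z_-,2)$. Since $g^nQ$ shrinks to $(x_-,y_-)$, the extension is the inverse of \eqref{eq:model} when $z$ is close to $z_-$. Thus it gives an immersion $Q\times[z_-,2)\to W$.

The same argument applies to $Q'\times(1,6)$. The relevant lines are now the second $z$-line, the $x$-line at height $3$ and the $y$-line at height $4$, and we have $g'^{-1}Q'\subset Q'$. We obtain an immersion $Q'\times(1,z_+]\to W$. The rectangle
$$Q\cap Q'=(g'\xi,\xi)\times(\eta,g^{-1}\eta)$$
is nonempty and shrinks to $(1,2)$. Over it the two immersions agree near $o$, and hence for $1<z<2$. This gives the box.

The sides of $Q\cap Q'$ have lengths $(\lambda_1-1)(x_+-\xi)$ and $(\lambda_2-1)(\eta-y_-)$, which are $(\lambda_i-1)(1+o(1))$. Both $\gamma_-=g^{-1}$ and $\gamma_+=g'^{-1}$ move its points by $(\lambda_i-1)(1+o(1))$ in the $i$-th coordinate. Rescaling $Q\cap Q'$ to $U$ gives (iii).\qed

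\section{Closed hyperbolic affine 3-manifolds}

In this section, we glue copies of $W$, find three bridges in the result, and perform the surgery of Section 3. The applications are given at the end.

\begin{thm}\label{thm:main}
There is a closed orientable hyperbolic 3-manifold $M$ with a diagonal affine structure. In particular, $TM$ carries a left-symmetric algebroid structure whose commutator is the Lie bracket of vector fields.
\end{thm}
\pf Combine Propositions \ref{pro:bridges} and \ref{pro:hyperbolic} below.\qed

Take an even number of copies $W_i$ of $W$, indexed cyclically. In each of the three directions, glue $\partial_+W_i$ to $\partial_+W_{i+1}$ for even $i$, and $\partial_-W_i$ to $\partial_-W_{i+1}$ for odd $i$, with arbitrary twists. We call the resulting closed diagonal affine manifold $N$ a {\bf necklace}. It is orientable, since the copies can be oriented alternately. Because $W^\circ$ is hyperbolic, $N$ is irreducible, the gluing tori are incompressible, and every incompressible torus in $N$ is isotopic to one of them.

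\begin{pro}\label{pro:bridges}
For small $\varepsilon>0$, there is a necklace $N$ with three disjoint bridges, one in each direction, such that
\begin{itemize}
\item[\rm(i)] every gluing torus is crossed exactly once by one of the six saddle geodesics;
\item[\rm(ii)] the fundamental group of the graph of each bridge injects into $\pi_1(N)$.
\end{itemize}
\end{pro}

\begin{pro}\label{pro:hyperbolic}
Let $N$ be as in Proposition \ref{pro:bridges}. The manifold $M$ obtained from its three bridges by Proposition \ref{pro:surgery} is orientable and hyperbolic.
\end{pro}

The proofs require some preparation. Fix a direction and consider a gluing with twist $h$. Suppose that $w\in U$ and $\gamma_\pm^kh(w)\in U$ for some integer $k$. By Proposition \ref{pro:box} (i), the segment over $w$ in the box of $W_i$ continues as the segment over $\gamma_\pm^kh(w)$ in the box of $W_{i+1}$. The change of coordinates is $R\gamma_\pm^kh$.

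A {\bf word} is a sequence of an even number of twists, alternately for $\partial_+W$ and $\partial_-W$. A word {\bf carries} a compact set $K\subset U$ {\bf by} a map $A$ if one can choose an integer $k$ for each twist so that all successive images of $K$ lie in $U$, and the composite change of coordinates has transverse part $A$. The word then also carries a neighborhood of $K$ by $A$. The longitudinal multiplier of the composite is positive.

\begin{lem}\label{lem:idle}
Let $A$ be a positive diagonal map of $\R^2$, and let $K$ be compact with $K\cup AK\subset U$. Then some word carries $K$ by $A$, with all integers equal to zero. Locally it can be chosen to depend continuously on $A$.
\end{lem}
\pf By Proposition \ref{pro:box} (ii) and (iii), the two apexes differ in both transverse coordinates. Dilations about two distinct points span the Lie algebra of the affine group of the line. So every map close to the identity is a product $h_-h_+$ of transverse parts of small twists, which depend continuously on it.

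Put $A_t=(1-t)\id+tA$ for $0\le t\le1$. By convexity, the sets $A_tK$ lie in a compact subset of $U$. It suffices to factor the maps $A_{(i+1)/n}A_{i/n}^{-1}$ for a large $n$.\qed

For a real number $\tau$ near $0$, put
$$u=(\tau-\tfrac15)\one,\quad u'=(\tau+\tfrac15)\one,\quad S(w)=u+\lambda(w-u),\quad S'(w)=u'+\lambda^{-1}(w-u').$$

\begin{lem}\label{lem:words}
Let $\varepsilon>0$ be small. For $\tau$ in an interval around $0$, there are words $\omega,\omega'$, continuous in $\tau$, such that
\begin{itemize}
\item[\rm(i)] $\omega$ carries $[u,\tau\one]$ by $S$ and $\{u'\}$ by $S'$;
\item[\rm(ii)] $\omega'$ carries $\{u\}$ by $S$ and $[\tau\one,u']$ by $S'$.
\end{itemize}
In both words the longitudinal multiplier is $\mu^{-1}$ for $S$ and $\mu$ for $S'$.
\end{lem}
\pf Let $t=\frac25$ in case (i) and $t=\frac35$ in case (ii). We work with transverse parts. The map
$$\kappa=\gamma_-^{\,t}S^{-1}S'\gamma_-^{\,1-t}$$
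has multipliers $\lambda^{-1}$, as does $\gamma_+$. Both converge to the translation by $\one$ as $\varepsilon\to0$. Hence the linear map $A(w)=\gamma_+(0)w/\kappa(0)$ tends to the identity and satisfies $A\kappa A^{-1}=\gamma_+$. The map $A'=S\gamma_-^{-t}A^{-1}\gamma_+^{\,t}$ also tends to the identity, and we have
\begin{equation}\label{eq:branches}
A'\gamma_+^{-t}A\gamma_-^{\,t}=S,\qquad A'\gamma_+^{\,1-t}A\gamma_-^{\,t-1}=S'.
\end{equation}
Form a word from the following steps, inserting trivial twists to keep the alternation:
\begin{itemize}
\item the twist $\gamma_-^{\,t}$, with the integer $0$ for the first set and $-1$ for the second;
\item a word for $A$ from Lemma \ref{lem:idle};
\item the twist $\gamma_+^{-t}$, with the integer $0$ for the first set and $1$ for the second;
\item a word for $A'$ from Lemma \ref{lem:idle}.
\end{itemize}
We check that the sets stay in $U$. In the limit $\varepsilon,\tau\to0$, the first step moves them to $[\frac15,\frac25]^2$ and $\{-\frac25\one\}$ in case (i). In case (ii) it moves them to $\{\frac25\one\}$ and $[-\frac25,-\frac15]^2$. The third step moves them back. All these sets lie in $U$, so the steps are allowed for small $\varepsilon$ and $\tau$.

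By \eqref{eq:branches}, the two sets are carried by $S$ and $S'$. The second composite contains the extra factors $\gamma_-^{-1}$ and $\gamma_+$. So its longitudinal multiplier is $\mu^2$ times that of the first. Changing the longitudinal part of one twist makes the first multiplier equal to $\mu^{-1}$.\qed

From now on $\varepsilon$ is fixed. Let $\Xi\subset U$ consist of the points $u,u',S^{-i}(\tau\one)$, $i\ge1$, with all their successive images along $\omega$, and of the points $u,u',S'^{\,i}(\tau\one)$, $i\ge0$, with all their successive images along $\omega'$. This set is compact and countable. We use subscripts to distinguish the three directions.

\begin{lem}\label{lem:generic}
One can choose $\tau_x,\tau_y,\tau_z$ so that, for any two different directions $d,e$, the segments of $B_d$ over $\Xi_d$ are disjoint in $W$ from the segments of $B_e$ over $u_e$ and $u'_e$.
\end{lem}
\pf The coordinate other than $d$ and $e$ is constant on both kinds of segments. If two segments meet, its two values are related by one of countably many invertible affine maps, determined by the holonomy of $W$ and the two boxes. The points of $\Xi_d$ are given by countably many continuous functions of $\tau_d$. So an intersection implies one of countably many equations
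$$f(\tau_d)=\tau_e\pm\tfrac15,$$
with $f$ continuous. Each equation defines a closed nowhere dense set of parameters, and Baire's theorem applies.\qed

\noindent{\bf Proof of Proposition \ref{pro:bridges}.}
Fix the parameters as in Lemma \ref{lem:generic}. After adding trivial twists, the six words have a common length $k$. Let $n$ be large. Take $6kn$ copies of $W$, and divide the indices into three consecutive blocks of length $2kn$, one for each direction, each starting at an even index. For a given direction, use in its own block $n$ copies of $\omega$ followed by $n$ copies of $\omega'$. In the other two blocks use trivial twists. This defines $N$.

Fix a direction. Use the coordinates of the box $B$ in the copy of $W$ between the last $\omega$ and the first $\omega'$. This copy has even index, so moving forward around the necklace means increasing the longitudinal coordinate. Since $Su=u$ and $S'u'=u'$, the segments over $u$ and $u'$ close up after one turn. They give closed leaves $c,c'$, each crossing every gluing torus of this direction exactly once. This will give (i).

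The forward holonomy of a closed leaf is the inverse of the composite change of coordinates. Put $\Lambda=\lambda^{-2n}$ and $\nu=\mu^{-2n}$. The forward holonomy of $c$ has multipliers $(\Lambda,\nu^{-1})$, and that of $c'$ has multipliers $(\Lambda^{-1},\nu)$. Hence $c$ and $c'$ are distinct saddle geodesics. Both holonomies move $B$ upward. So the first fixes a level below $B$, and the second fixes a level above $B$.

Translate $\tau\one$ to the origin, and normalize the longitudinal coordinate so that these levels are $\nu$ and $1-\nu$. With $v=\frac15\one$, the two holonomies become the maps $s$ and $s'^{-1}$ of Section 3. For large $n$ we have $\Lambda<\frac13\one$ and $\nu<\frac12$, and the rectangle $D$ shrinks to the origin as $n\to\infty$.

Follow the segments over $D$ forward. The word $\omega'$ carries a fixed rectangular neighborhood of $[\tau\one,u']$ by $S'$, and $S'$ maps this neighborhood into itself. After $n$ such words, $D$ has been moved into an arbitrarily small neighborhood of $u'$. There both words act by the contraction $S'$. So from $B$ onward these leaves pass through the same boxes as $c'$, with the same changes of coordinates, and they converge to $c'$. When followed backward, they converge to $c$ in the same way, since $S^{-1}$ is a contraction. After blowing up $c$ and $c'$, they form an immersion of $D\times[\nu,1-\nu]$ which is the natural map near both faces. This is a bridge.

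In the block of direction $d$, the bridge of direction $d$ lies in an arbitrarily small neighborhood of the segments over $\Xi_d$, if $n$ is large. In the other blocks it lies in an arbitrarily small neighborhood of the segments over $u_d,u'_d\in\Xi_d$. These compact subsets of $W$ do not depend on $n$. By Lemma \ref{lem:generic}, the three bridges are disjoint for large $n$.

It remains to prove (ii). The group $\pi_1(N)$ acts on the tree dual to the lifts of the gluing tori. Take the lifts of $c$ and $c'$ through one lift of $B$. The image of the fundamental group of the graph is generated by the deck transformations along these two lifts. Each lift enters and leaves every piece through different boundary planes. So it determines a line in the tree, which is translated by $6kn$.

Within $k$ gluings on either side of $B$ there is a gluing at which the integers used for $c$ and $c'$ differ. Just beyond the first such gluing, the two lifts lie in lifts of the box which differ by a nontrivial element of the stabilizer of the entry plane. Distinct cusps of a hyperbolic manifold have trivially intersecting stabilizers. Therefore the two lifts leave that piece through different planes. The two lines in the tree thus overlap in a segment of length at most $2k<6kn$. By the ping-pong lemma for trees \cite{CM}, the two deck transformations freely generate a free group of rank two.\qed

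Let $M$ be as in Proposition \ref{pro:hyperbolic}. Let $\Theta\subset N$ be the union of the three graphs and let $Z$ be its exterior. Thus $M$ is the union of $Z$ and three pieces $X$, and $\Int Z$ is an open affine submanifold of both $M$ and $N$. The manifold $M$ is orientable, since each $X$ is orientable and is attached along a connected surface.

\begin{lem}\label{lem:holonomy}
The foliation $\huaF_z$ of $M$ has no compact leaf. Consequently, no incompressible torus in $M$ has trivial affine holonomy.
\end{lem}
\pf Let $F$ be a compact leaf. By Lemma \ref{lem:leafX} it lies in $\Int Z$, so it is also a compact leaf in $N$. It is not a gluing torus, by Proposition \ref{pro:bridges} (i). Hence it misses the gluing tori of the $z$-direction, and it is transverse to the others.

Let $F_0$ be a component of its intersection with a copy of $W$. It is an orientable surface. The $x$-direction is a line field on $F_0$ which is tangent or transverse to each boundary circle. So $F_0$ is a torus or an annulus. By Proposition \ref{pro:W}, its interior projects openly to the Euclidean $(x,y)$-torus. Therefore it meets a Euclidean $z$-circle in $W^\circ$, and all intersections have the same sign. Thus $F_0$ is nonseparating in $W$. But a compact orientable manifold with finite-volume hyperbolic interior contains no nonseparating torus or annulus.

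It follows that $\huaF_z$ is taut. An incompressible torus with trivial holonomy lifts to the cover of degree at most two on which $\huaF_z$ is co-oriented. Apply Theorem \ref{thm:RT} there. The immersed torus cannot lie in a leaf, as there are no compact leaves. Its holonomy is still trivial, so the developed $z$-coordinate is a function on it. A maximum of this function is a tangency which is not a saddle, a contradiction.\qed

\noindent{\bf Proof of Proposition \ref{pro:hyperbolic}.}
By Proposition \ref{pro:bridges} (ii), no cycle of $\Theta$ lies in a ball of $N$, and no component of $\Theta$ lies in a solid torus. In particular $Z$ is irreducible.

We show that $\partial Z$ is incompressible in $Z$. The boundary of a compressing disc lies on a handlebody neighborhood of a component of $\Theta$. It is null-homotopic in $N$, and hence in that handlebody. By Dehn's lemma it bounds a disc there. The two discs form a sphere, which bounds a ball in $N$. The second disc therefore separates the handlebody into two solid tori, and one of them lies in the ball. This is impossible.

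Together with Lemma \ref{lem:X}, this shows that $M$ is irreducible and that $\partial Z$ is incompressible in $M$. If $M$ were Seifert fibered, these three surfaces of genus two could be made horizontal, and they would cut $M$ into $I$-bundles. But $Z$ is connected and has three boundary components. So $M$ is not Seifert fibered.

By Theorem \ref{thm:Thurston}, it remains to exclude an incompressible torus $T\subset M$. Isotope $T$ to meet $\partial Z$ minimally. By Lemma \ref{lem:X}, it does not lie in a piece $X$.

Suppose that $T\subset Z$. It has intersection number zero with all six saddle geodesics. By Proposition \ref{pro:bridges} (i), it is not isotopic in $N$ to a gluing torus. Hence it is compressible in $N$, so it bounds a solid torus or lies in a ball. Such a solid torus contains no component of $\Theta$. It therefore lies in $Z$, which contradicts the incompressibility of $T$. If $T$ lies in a ball of $N$, then it has trivial holonomy, which contradicts Lemma \ref{lem:holonomy}.

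Suppose that $T$ meets $\partial Z$. By minimality, it is cut into essential annuli in $Z$ and in the pieces $X$. Let $F$ be one of the annuli in $Z$. By Lemma \ref{lem:X} and Proposition \ref{pro:surgery}, its boundary curves are meridians of edges of $\Theta$. Capping them with disjoint meridian discs gives a sphere which meets $\Theta$ in two points. It bounds a ball $C\subset N$. The graph $C\cap\Theta$ has no cycle and has exactly two endpoints. So it is an arc inside one edge, and $E=C\cap Z$ is a knot exterior.

If the knot is trivial, then $F$ is boundary-parallel, a contradiction. Otherwise $\partial E$ is incompressible in $E$. The group $\pi_1(E)$ injects into $\pi_1(Z)$ because $F$ is incompressible, and $\pi_1(Z)$ injects into $\pi_1(M)$. Thus $\partial E$, pushed slightly into $E$, is an incompressible torus in $M$. It lies in the ball $C$, so its holonomy is trivial. This contradicts Lemma \ref{lem:holonomy}.\qed

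A closed hyperbolic manifold has positive simplicial volume, and $\|M\times M'\|\ge\|M\|\,\|M'\|$ by \cite{Gromov}. Taking powers of $M$, we obtain

\begin{cor}
In every positive dimension divisible by three, there is a closed aspherical affine manifold with positive simplicial volume.
\end{cor}

Sun proved that every closed oriented hyperbolic 3-manifold has a finite cover which maps with degree two to any given closed connected oriented 3-manifold \cite{Sun}. Since affine structures lift to covers, we have

\begin{cor}
Every closed connected oriented 3-manifold is the target of a map of degree two from a closed affine 3-manifold.
\end{cor}

Finally we return to left-symmetric bialgebroids. Let $H$ be a symmetric contravariant 2-tensor on an affine manifold which satisfies, in affine coordinates,
\begin{equation}\label{eq:S}
\sum_l\big(H^{il}\partial_lH^{jk}-H^{jl}\partial_lH^{ik}\big)=0.
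\end{equation}
By \cite{LSB}, $H$ defines a left-symmetric algebroid $T^*_HM$ with anchor $H^\sharp$. Moreover, $(T_\nabla M,T^*_HM)$ is a left-symmetric bialgebroid, and so it gives a Manin triple.

\begin{cor}
There is a closed hyperbolic 3-manifold $M$ with a left-symmetric bialgebroid $(T_\nabla M,T^*_HM)$ for which $H$ vanishes nowhere.
\end{cor}
\pf Take $M$ from Theorem \ref{thm:main}. The tensor square of the line field in the $z$-direction is trivial. Let $H$ be a nowhere vanishing section of it. In a diagonal chart only $H^{33}$ is nonzero, so \eqref{eq:S} holds.\qed

\begin{rmk}
The holonomy group of $M$ is metabelian, so the holonomy representation is not injective. In particular, the affine structure is incomplete. This agrees with the theorems of \cite{BCL} and \cite{FG}. All the closed manifolds above have Euler characteristic zero, so they do not decide Chern's conjecture. We do not know whether $M$ carries a pseudo-Hessian metric.
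\end{rmk}

\end{document}
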